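# Kobayashi hyperbolicity at one point implies log general type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a quasi-projective variety which is Kobayashi hyperbolic, or hyperbolic modulo a proper closed subset, is of log general type. This is one implication of the logarithmic form of Lang's conjecture. More generally, a smooth compact Kähler orbifold pair $(X,\Delta)$ is of general type as soon as its Kobayashi–Royden indicatrix is bounded at a single point. For $\Delta=0$ this answers a question of S. Zhang. We also prove a sharp lower bound for the volume of $K_X+\Delta$, and the logarithmic version of Kobayashi's ampleness conjecture.

## 1. Introduction

Lang [La] conjectured that a projective variety is of general type if and only if it is Kobayashi hyperbolic modulo a proper subvariety. The conjecture has a standard extension to quasi-projective varieties, and Campana [Ca] extended this picture to orbifold pairs. We prove that hyperbolicity implies general type in both extensions.

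Let $X$ be a compact connected Kähler manifold of dimension $n\ge1$, and let
$$\Delta=\sum_i\Big(1-\frac1{m_i}\Big)D_i,\qquad m_i\in\{2,3,\dots,\infty\},$$
have simple normal crossing support. Put $D=\sum_{m_i=\infty}D_i$ and $X^\circ=X\setminus\operatorname{Supp}\Delta$.

A *$\Delta$-disc* is a holomorphic map $f:\mathbb D\to X\setminus D$ with $f(0)\in X^\circ$ such that $f^*D_i$ is divisible by $m_i$ whenever $m_i<\infty$. The *indicatrix* at $x\in X^\circ$ is
$$I_x=\{f'(0): f\text{ is a $\Delta$-disc},\ f(0)=x\}\subset T_xX.$$
Allowing all multiplicities $\ge m_i$ would enlarge $I_x$, so our results also hold with that convention.

**Theorem A.** *If $I_x$ is bounded for one point $x\in X^\circ$, then $K_X+\Delta$ is big. In particular, $X$ is projective.*

Identify Hermitian forms with real $(1,1)$-forms, and define a volume form on $X^\circ$ by
$$\nu(x)=(n+1)^n\sup\{q^n: q\ge0\text{ is a Hermitian form on }T_xX,\ q\le1\text{ on }I_x\}.$$
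Thus $\nu(x)>0$ exactly when $I_x$ is bounded.

**Theorem B.** *For every pair $(X,\Delta)$ as above,*
$$\int_{X^\circ}\nu\le(2\pi)^n\operatorname{vol}(K_X+\Delta).$$

Equality holds for compact ball quotients and for hyperbolic orbifold curves, where $\nu$ is the Kähler–Einstein volume form.

A complex space is *hyperbolic modulo* a closed set $\Xi$ if distinct points have positive Kobayashi distance unless both lie in $\Xi$.

**Corollary C.** *Let $V$ be an irreducible quasi-projective variety, possibly singular.*

1. *If $V$ is hyperbolic modulo $\Xi$, then every positive-dimensional irreducible subvariety $Z\not\subset\Xi$ is of log general type.*
2. *If $V$ has a holomorphic map to a Kobayashi hyperbolic complex space that is an immersion at some smooth point, then $V$ is of log general type. The target need not be compact or algebraic.*

**Corollary D.** *Suppose that $\Delta=D$, and that no stratum $\bigcap_{i\in J}D_i\setminus\bigcup_{i\notin J}D_i$ contains a nonconstant entire curve. Here $J=\emptyset$ gives the stratum $X\setminus D$. Then $K_X+D$ is ample.*

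### Previous results

The best general results concern compact spaces without boundary.

- OpenAI [OAI] proved that a compact hyperbolic Kähler manifold has ample canonical bundle; see also [Iw, LSWZ].
- Qin and Tian [QT] removed the Kähler assumption. They also proved that a compact space in Fujiki's class $\mathcal C$ with a generically finite map to a *compact* hyperbolic space is of general type. Their argument applies when $\Delta=0$ and the indicatrices are uniformly bounded on an open set, and it gives the corresponding volume bound for smooth forms $q$. We regard that case as theirs.
- S. Zhang [Zh, Theorem C] proved Theorem A when $\Delta=0$ and $K_X$ is nef. He asked whether nefness can be dropped [Zh, Question 1.3].

For noncompact varieties, log general type was known under additional hypotheses. Examples are a Kähler metric whose holomorphic sectional curvature has a negative upper bound [Gu], or suitable representations of the fundamental group [CDY]. For projective pairs as in Corollary D, nefness was known [LZ, Sv].

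To my knowledge, the logarithmic and orbifold cases of Theorems A and B are new. So is Theorem A for $\Delta=0$ at an arbitrary single point. We make no claim about the converse implication, or about noncompact varieties that are only Brody hyperbolic.

### Method

The scheme comes from Y. Zhang and T. Zheng [ZZ], who build on [WY, DT]. They follow the Wu–Yau path of Monge–Ampère equations in the classes $2\pi c_1(K_X)+t[\omega]$. Negativity on a small set keeps the potential $\varphi$ from tending to $-\infty$. The Hartogs lemma and Jensen's inequality then bound $\int e^\varphi\omega^n$ from below, uniformly up to the end of the path, with no nefness assumption. We follow the path to the boundary of the big cone, and shrink the small set to a point.

Curvature is replaced by the second variation of extremal discs, as in [OAI]. We also use the Green energy penalty of [LSWZ, QT], the ball potential of [Zh], and the idea from [QT] of testing with Hermitian metrics and applying Boucksom's volume formula. All the disc estimates we need are proved below.

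There are three further ingredients.

1. A barrier along $D$ converts smooth supersolutions on the compactification into complete metrics, with arbitrarily small loss (Lemma 4.2).
2. The given point may lie in the base locus of $K_X+\Delta+t\omega$, where the usual disc functional need not be bounded below. We renormalize it by the homogeneous part of a singular potential (Lemma 4.1). The Hartogs lemma makes the cost uniform in $t$.
3. Uniformly elliptic approximations to the Wu–Yau equation supply smooth supersolutions in classes that are not nef (Lemma 5.1).

## 2. Preliminaries

We write $dd^c=i\partial\bar\partial$. For a volume form $\Omega$ and a frame $s=(s_1,\dots,s_n)$, let $\Omega[s]$ be the value of $\Omega$ on $s$, normalized so that $h^n[s]=\det(h(s_j,s_k))$ for Hermitian metrics $h$.

### Results used

**(F1)** (Boucksom [Bo].) For a real $(1,1)$-class on $X$, let $\operatorname{vol}$ be the supremum of $\int T_{ac}^n$ over the closed positive currents $T$ in the class, or zero if there are none. This function is continuous, and it is positive exactly on the open cone of big classes. On first Chern classes of $\mathbb Q$-line bundles it is the usual volume.

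**(F2)** (Demailly [De].) A big class contains a closed positive current whose local potentials have the form $\mu\log\sum_j|g_j|^2+O(1)$, with $\mu>0$ and finitely many holomorphic functions $g_j$.

**(F3)** (Hartogs lemma on $\mathbb P^{n-1}$ [GZ, Proposition 2.7].) Let $R$ be plurisubharmonic on $\mathbb C^n$, with $R(\zeta v)=R(v)+p\log|\zeta|^2$. If its maximum on the unit sphere is $0$, then its mean on that sphere is at least $-C_np$.

**(F4)** (Forstnerič [Fo, Theorem 1.1].) The holomorphic discs of class $W^{1,3}$ in a complex manifold $M$ form a complex Banach manifold. Its tangent space at $f$ consists of the holomorphic $W^{1,3}$ sections of $f^*TM$.

**(F5)** (Mean value inequality [MS, §4.3].) If $a\ge0$ and $a_{z\bar z}\ge-Ka^2$ on $B(z_0,r)$, then $a(z_0)\le Cr^{-2}\int_{B(z_0,r)}a$, provided the integral is smaller than a positive constant depending only on $K$.

### The orbifold

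Give $X$ the orbifold structure $\mathcal X$ whose charts extract an $m_i$-th root of a local equation of $D_i$, for each finite $m_i$. Put $U=\mathcal X\setminus D$. From now on, functions, forms and metrics are smooth if they are smooth in these charts. When $\Delta=D$, this has its usual meaning.

A $\Delta$-disc lifts locally to the charts. The lift is unique up to the chart group, because the disc is not contained in $\operatorname{Supp}\Delta$. Hence $f^*TU$ and pullbacks of forms are well defined. Below, "disc" means $\Delta$-disc. A *closed disc* is one that extends as a $\Delta$-disc to a larger radius.

Let $\sigma_i$ define $D_i$, and choose Hermitian metrics on $\mathcal O(D_i)$ with curvature forms $\theta_i$. If $\omega_X$ is a Kähler form on $X$ and $c>0$ is small, then
$$\omega=\omega_X+c\sum_{m_i<\infty}dd^c|\sigma_i|^{2/m_i}$$
is a Kähler form on $\mathcal X$. **All later sums and products indexed by $i$ run over the components of $D$.**

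For $0<\delta\le1$ and $t\ge0$, define on $U$
$$\Omega_\delta=\omega^n\prod_i\big(1+\delta|\sigma_i|^{-2}\big),\qquad \theta_{\delta,t}=dd^c\log\Omega_\delta+t\omega .$$
The second form extends smoothly to $\mathcal X$, since
$$\theta_{\delta,t}=-\operatorname{Ric}\omega+\sum_i\big(\theta_i+dd^c\log(|\sigma_i|^2+\delta)\big)+t\omega .$$
It differs from an ordinary smooth representative of
$$L_t=2\pi c_1(K_X+\Delta)+t[\omega_X]$$
by $dd^c$ of a function that is smooth on $\mathcal X$, and hence continuous on $X$. So $\theta_{\delta,t}$-plurisubharmonic functions on $\mathcal X$ are the potentials of closed positive currents in $L_t$ on $X$.

### The complete metric

Put $\ell_i=-\log|\sigma_i|^2$, and scale the metrics so that every $\ell_i$ is everywhere large. Set
$$\gamma=\sum_i\frac{\sqrt{-1}\,\partial\ell_i\wedge\bar\partial\ell_i}{\ell_i^2},\qquad
\eta=\omega-\sum_i dd^c\log\ell_i=\omega-\sum_i\frac{\theta_i}{\ell_i}+\gamma .$$
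This is the usual complete Kähler metric of Poincaré type on $U$.

Call a Hermitian metric $h$ on $U$ *tame* if it is uniformly equivalent to $\eta$ and its first two $\eta$-covariant derivatives are bounded. The curvature of $\eta$ is bounded, and $g+\kappa\gamma$ is tame for every Hermitian metric $g$ on $\mathcal X$ and every $\kappa>0$.

To check these facts near $D$, substitute $z_i=e^{-\Lambda_i\zeta_i}$ for the local equations of $D$, with $|\zeta_i-1|<1/2$ and $\Lambda_i$ large. In these coordinates, smooth forms on $\mathcal X$, the functions $1/\ell_i$ and the forms $\partial\ell_i/\ell_i$ have derivatives of each order bounded independently of the $\Lambda_i$. Both metrics are uniformly equivalent to the Euclidean one.

A tame metric $h$ has bounded Chern curvature, and $dd^c\operatorname{tr}_h\eta$ is bounded with respect to $\eta$.

## 3. An inequality for discs

Let $d\lambda$ be Lebesgue measure on $\mathbb D$, normalized to have mass one. For a real $(1,1)$-form $\alpha$ and a disc $f$, write $f^*\alpha=a_\alpha\,i\,dz\wedge d\bar z$ and put
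$$T_f(\alpha)=\int_{\mathbb D}\log|z|^{-2}\,a_\alpha\,d\lambda .$$
Write $\langle\cdot\rangle$ for the mean over $\partial\mathbb D$. For closed discs, Jensen's formula reads
$$T_f(dd^c\varphi)=\langle\varphi\circ f\rangle-\varphi(f(0)).$$

**Proposition 3.1.** *On $U$, let $h$ be a tame metric, $\Omega$ a smooth volume form, and $\alpha$ a smooth closed real $(1,1)$-form bounded with respect to $\eta$. Assume that*
$$h^n\le\Omega,\qquad dd^c\log\Omega\le\alpha,\qquad \operatorname{tr}_h\alpha\le n .$$
*Let $x\in X^\circ$, and let $q$ be a positive definite Hermitian form with $\sup_{I_x}q<1$. Let $R=\mu\log\sum_j|P_j|^2$, where $\mu>0$ and the $P_j$ are polynomials on $T_xX$, not all zero. Assume that $R\le0$ on $I_x$, and that for some constant $C$,*
$$T_f(\alpha)\ge R(f'(0))-C\tag{3.1}$$
*for all closed discs centred at $x$. Then all these discs satisfy*
$$T_f(\alpha)\ge R(f'(0))+\log\frac{(n+1)^nq^n}{\Omega(x)}.\tag{3.2}$$

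Thus an arbitrary constant in (3.1) improves to an explicit one. We first construct the variations used in the proof. A disc is *of class $W^{1,3}$* if it extends continuously to a map $\overline{\mathbb D}\to U$ whose local lifts are $W^{1,3}$.

**Lemma 3.2.** *Let $f$ be a disc of class $W^{1,3}$ centred at $x$, and let $h$ be a Hermitian metric on $U$.*

1. *The bundle $f^*TU$ has a holomorphic $W^{1,3}$ frame $s$ that is $h$-unitary on $\partial\mathbb D$.*
2. *For each $j$, there is a family $f_\tau$ of discs centred at $x$, holomorphic in $\tau$ with values in $W^{1,3}$, such that $f_0=f$ and $\partial_\tau f_\tau|_{\tau=0}=zs_j$.*
3. *If $x_k\to x$, there are discs centred at $x_k$ that converge to $f$.*

*Proof.* In any $W^{1,3}$ frame, the $\bar\partial$-operator has a coefficient matrix in $L^3$. Extend this matrix by zero to $\mathbb C$. The Cauchy transform gives invertible $W^{1,3}$ solutions on small discs. These define a holomorphic bundle on $\mathbb C$, which is trivial. So $f^*TU$ has a holomorphic $W^{1,3}$ frame on $\overline{\mathbb D}$.

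We make it unitary on the boundary by Wiener–Masani factorization [WM], recalling the proof to keep track of regularity. The boundary Gram matrix $H$ has entries in the trace algebra $\mathcal B=W^{2/3,3}(\partial\mathbb D)$. Trigonometric polynomials are dense in $\mathcal B$, and the Riesz projection $\Pi:\mathcal B\to\mathcal B_+$ is bounded. Hence Hankel operators with symbols in $\mathcal B$ are compact, and $y\mapsto\Pi(Hy)$ is Fredholm on $\mathcal B_+^n$. Its index is zero, by the linear homotopy from $H$ to the identity. It is injective because $H>0$.

We can therefore solve $\Pi(HS)=\mathrm{Id}$ with $S$ holomorphic. Then $HS=Q^*$ on the circle, with $Q$ holomorphic. The matrix $QS=S^*HS$ is holomorphic and Hermitian on the circle, so it is a constant $M\ge0$. If $My=0$, then $Sy=0$, so $y=\Pi(HS)y=0$. Thus $M>0$, and $S$ is invertible on $\overline{\mathbb D}$. Changing the frame by $SM^{-1/2}$ proves (1).

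The frame bundle $\mathrm{Fr}$ of $U$ is a complex manifold, since the chart groups act freely on frames. The frame $s$ is a holomorphic $W^{1,3}$ lift $\tilde f$ of $f$ to $\mathrm{Fr}$. Each $s_j$ lifts to a holomorphic $W^{1,3}$ section $\tilde s_j$ of $\tilde f^*T\mathrm{Fr}$. Indeed, patch local lifts and correct the result by the Cauchy transform in the trivial vertical bundle.

The bundle $\tilde f^*T\mathrm{Fr}$ also has a holomorphic $W^{1,3}$ frame. So evaluation at $0$ is a submersion at $\tilde f$ on the Banach manifold of (F4). This proves (3). For (2), take a holomorphic curve tangent to $z\tilde s_j$ in the fibre of this submersion, and project it to $U$. ∎

*Proof of Proposition 3.1.* Let $G$ be the Green operator
$$G[w](z)=\int_{\mathbb D}\log\Big|\frac{1-z\bar\zeta}{z-\zeta}\Big|^2w(\zeta)\,d\lambda(\zeta),$$
so that $G[w]_{z\bar z}=-w$. For a disc $f$, put $a=a_\eta=|f'|_\eta^2$ and
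$$A(f)=\int a\,d\lambda,\qquad E(f)=\int a\,G[a]\,d\lambda .$$
Let $\mathcal D$ be the set of discs centred at $x$ with $A+E<\infty$. Define
$$\Phi=-(n+1)\log(1-q)+R,\qquad
J_\varepsilon(f)=T_f(\alpha)-\Phi(f'(0))+\varepsilon\big(A(f)+E(f)\big),$$
and let $j_\varepsilon=\inf_{\mathcal D}J_\varepsilon$ for $\varepsilon\ge0$. We allow $J_\varepsilon$ to take the value $+\infty$.

For $0<r<1$, the dilate $f^r(z)=f(rz)$ satisfies
$$|T_f(\alpha)-T_{f^r}(\alpha)|\le CA(f)\log r^{-2}.\tag{3.3}$$
So (3.1) extends to $\mathcal D$, and $j_0>-\infty$. A small linear disc in a general direction shows that $j_\varepsilon<\infty$. Also $j_\varepsilon\downarrow j_0$ as $\varepsilon\downarrow0$.

**Step 1: minimizers exist.** Fix $\varepsilon>0$. Along a minimizing sequence, $A$ and $E$ are bounded. For $z$ in a compact set $K\subset\mathbb D$ and small $r$,
$$\Big(\int_{B(z,r)}a\,d\lambda\Big)^2\log\frac{c_K}{r^2}\le E .$$
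Since $\eta$ has bounded curvature, $a_{z\bar z}\ge-Ca^2$. Thus (F5) bounds $a$ locally uniformly along the sequence.

The centre is fixed and $\eta$ is complete. A subsequence therefore converges locally uniformly to a holomorphic map $f_\varepsilon$ into $X\setminus D$. By Hurwitz's theorem it is a $\Delta$-disc, and the local lifts converge after passing to a further subsequence.

The functionals $A$ and $E$ are lower semicontinuous by Fatou's lemma. The values $T_f(\alpha)$ converge, because the areas are bounded and the weight $\log|z|^{-2}$ vanishes at the boundary. Finally, $-\Phi$ is continuous on $\overline{I_x}$ with values in $(-\infty,+\infty]$. So $f_\varepsilon$ minimizes $J_\varepsilon$. In particular $R(f_\varepsilon'(0))>-\infty$, and $\Phi$ is smooth near $f_\varepsilon'(0)$. Since $J_0\ge j_0$,
$$J_0(f_\varepsilon)\to j_0,\qquad \varepsilon A(f_\varepsilon)\le j_\varepsilon-j_0\to0\qquad(\varepsilon\to0).\tag{3.4}$$

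**Step 2: boundary regularity.** Write $f=f_\varepsilon$. Monotonicity of the Green function in the domain gives $E(f^r)\le E(f)$. Comparing $f$ with $f^r$ and using (3.3), we get
$$\int_{|z|>r}a\,d\lambda\le C_f(1-r)$$
for $r$ near $1$. By (F5), $a(z)\le C_f(1-|z|)^{-1}$.

Completeness of $\eta$ now shows that $f$ extends continuously to a map $\overline{\mathbb D}\to U$. In particular its image stays away from $D$. On the annulus where $1-|z|\asymp2^{-k}$, the integral of $a^{3/2}$ is $O(2^{-k/2})$. Hence $f$ is of class $W^{1,3}$.

**Step 3: second variation.** Take the frame $s$ and the $n$ families given by Lemma 3.2. For a functional $\mathcal F$, let $\mathcal L\mathcal F$ be the sum over these families of $\partial_\tau\partial_{\bar\tau}\mathcal F(f_\tau)|_{\tau=0}$. We claim that
$$\mathcal LT(\alpha)\le n,\qquad \mathcal LE\le CA,\qquad \mathcal LA\le C(1+A),\tag{3.5}$$
where $C$ is independent of $f$ and $\varepsilon$.

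Consider one family $F(z,\tau)=f_\tau(z)$. For a closed real $(1,1)$-form with local potential $\rho$, put
$$a=(\rho\circ F)_{z\bar z},\qquad b=(\rho\circ F)_{\tau\bar z},\qquad c=(\rho\circ F)_{\tau\bar\tau}.$$
These functions do not depend on the choice of $\rho$, and
$$a_\tau=b_z,\qquad a_{\tau\bar\tau}=c_{z\bar z}.$$
The map $\tau\mapsto a$ is smooth with values in $L^{3/2}$, and $G:L^{3/2}\to C^0(\overline{\mathbb D})$ is bounded. This justifies differentiating all three functionals under the integral sign. The function $c$ is continuous on $\overline{\mathbb D}$, so
$$G[c_{z\bar z}]=Pc-c,$$
where $Pc$ is the Poisson extension of its boundary values.

*The term $T(\alpha)$.* For the form $\alpha$, the second derivative is $\langle c\rangle-c(0)$, and $c(0)=0$. Since $zs$ is $h$-unitary on the boundary,
$$\mathcal LT(\alpha)=\langle(\operatorname{tr}_h\alpha)\circ f\rangle\le n.$$

*The term $E$.* From now on, $a,b,c$ refer to $\eta$, so $|b|^2\le ac$. Put $u=G[a]$ and $y=G[a_\tau]\in W_0^{1,2}$. Then
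$$E_{\tau\bar\tau}=2\int u\,c_{z\bar z}\,d\lambda+2\int\bar y\,a_\tau\,d\lambda .$$
The first integral equals $\int a(Pc-c)\,d\lambda$. Integrating the second by parts in two ways gives
$$\int\bar y\,a_\tau\,d\lambda=\int|y_{\bar z}|^2d\lambda=-\int b\,\overline{y_{\bar z}}\,d\lambda .$$
By Cauchy–Schwarz, it is at most $\int|b|^2d\lambda\le\int ac\,d\lambda$. Therefore
$$E_{\tau\bar\tau}\le2\int a\,Pc\,d\lambda\le2A\sup_U\operatorname{tr}_h\eta .$$

*The term $A$.* Let $H$ and $N$ be the Gram matrices of $h$ and $\eta$ in the frame $s$. Let $\xi$ be a section of the dual bundle whose coefficients in the dual frame form a constant unit vector. Since $h$ has bounded curvature, $\log|\xi|_h^2-Cu$ is subharmonic. It vanishes on the boundary, so it is nonpositive. Thus $H^{-1}\le e^{Cu}\,\mathrm{Id}$.

Put $p=(\operatorname{tr}_h\eta)\circ f=\operatorname{tr}(H^{-1}N)$. This function is bounded, and $|p_{z\bar z}|\le Ca$. The sum of the $n$ functions $c$ is
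$$\hat c=|z|^2\operatorname{tr}N\ge|z|^2e^{-Cu}p\ge p-C'(u+1-|z|^2).$$
So $w=\hat c-p+C'(u+1-|z|^2)$ is nonnegative, vanishes on $\partial\mathbb D$, and has integrable Laplacian. It follows that $\int w_{z\bar z}\,d\lambda\le0$. Otherwise its circular means would increase strictly to $0$ near the boundary, contradicting $w\ge0$. Hence
$$\mathcal LA=\int\hat c_{z\bar z}\,d\lambda\le\int p_{z\bar z}\,d\lambda+C'(A+1).$$
This proves (3.5).

**Step 4: determinants.** Put $v=f'(0)$. Along the $j$-th family, $f_\tau'(0)$ is holomorphic in $\tau$ with derivative $s_j(0)$. Since $\mathcal LJ_\varepsilon\ge0$, (3.4) and (3.5) give
$$\sum_j(dd^c\Phi)_v\big(s_j(0),s_j(0)\big)\le n+o(1).\tag{3.6}$$
As $R$ is plurisubharmonic and $R(v)\le0$,
$$(dd^c\Phi)_v^n\ge(n+1)^n(1-q(v))^{-n-1}q^n\ge(n+1)^ne^{\Phi(v)}q^n .$$

The function $\log\Omega[s]$ is nonnegative on $\partial\mathbb D$, and $dd^c\log\Omega[s]\le f^*\alpha$. Jensen's formula gives $\Omega[s(0)]\ge e^{-T_f(\alpha)}$. The arithmetic–geometric mean inequality, applied to (3.6), now yields
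$$\frac{(n+1)^nq^n}{\Omega(x)}\,e^{-J_0(f_\varepsilon)}\le1+o(1).$$
Letting $\varepsilon\to0$, we obtain $j_0\ge\log\big((n+1)^nq^n/\Omega(x)\big)$. Since $\Phi\ge R$, this proves (3.2). ∎

## 4. Lower bounds for supersolutions

In this section, fix $\delta$ and $t$ with $L_t$ big, and write $\theta=\theta_{\delta,t}$. By (F2), choose a $\theta$-plurisubharmonic function $\psi\le0$ with analytic singularities. Fix $x\in X^\circ$ and a positive definite $q$ with $\sup_{I_x}q<1$.

Near $x$, write $\psi=\mu\log\sum_j|g_j|^2+O(1)$. Let $d\ge0$ be the least vanishing order of the $g_j$ at $x$, and let $P_j$ be their homogeneous parts of degree $d$. Put
$$R=\mu\log\sum_j|P_j|^2,$$
after multiplying all $P_j$ by one constant so that $\max_{q\le1}R=0$. Then
$$R(\zeta v)=R(v)+\mu d\log|\zeta|^2 .\tag{4.1}$$
If $\psi(x)>-\infty$, then $d=0$ and $R\equiv0$.

**Lemma 4.1.** *There is a constant $C$ such that $T_f(\theta)\ge R(f'(0))-C$ for all closed discs centred at $x$.*

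*Proof.* We may assume that $R(f'(0))>-\infty$. The function
$$w=\psi\circ f-\mu d\log|z|^2$$
is then bounded near $0$, and satisfies $dd^cw\ge-f^*\theta$ away from $0$. It extends across $0$ with the same inequality.

The coefficient of $z^d$ in $g_j\circ f$ is a fixed multiple of $P_j(f'(0))$. So $w(0)\ge R(f'(0))-C$, with $C$ independent of $f$. Jensen's formula gives $w(0)\le\langle w\rangle+T_f(\theta)\le T_f(\theta)$. ∎

The Wu–Yau equation in this class is
$$(\theta+dd^c\varphi)^n=e^\varphi\omega^n.$$
Call $\varphi\in C^\infty(\mathcal X)$ a *supersolution* for $\theta$ if there is a smooth Hermitian metric $g$ on $\mathcal X$ with
$$g^n\le e^\varphi\omega^n,\qquad \operatorname{tr}_g(\theta+dd^c\varphi)\le n .\tag{4.2}$$
No positivity of $\theta+dd^c\varphi$ is required.

**Lemma 4.2.** *Every supersolution $\varphi$ and every closed disc $f$ centred at $x$ satisfy*
$$\langle\varphi\circ f\rangle+T_f(\theta)\ge R(f'(0))+\log\frac{(n+1)^nq^n}{\Omega_\delta(x)} .\tag{4.3}$$

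*Proof.* We must replace $g$ by a complete metric. Enlarging $g$ can increase the trace of an indefinite form, so we first add a barrier. For $0<\beta\le1$, put
$$\varphi_\beta=\varphi+\beta\sum_i\log\ell_i,\qquad \alpha=\theta+dd^c\varphi_\beta=\chi-\beta\gamma,$$
where $\chi=\theta+dd^c\varphi+\beta\sum_i\theta_i/\ell_i$. There is $C_0>0$, independent of $\beta$, such that
$$-C_0g\le\chi\le C_0g,\qquad \operatorname{tr}_g\chi\le n(1+C_0\beta).$$

Let $h_0=g+\kappa\gamma$, with $0<\kappa\le\beta/C_0$. At any point, choose a $g$-unitary basis in which $\gamma$ is diagonal, with entries $\gamma_j\ge0$. Since $\kappa\chi_{j\bar j}\ge-\beta$,
$$\operatorname{tr}_{h_0}\alpha=\sum_j\frac{\chi_{j\bar j}-\beta\gamma_j}{1+\kappa\gamma_j}\le\sum_j\chi_{j\bar j}\le n(1+C_0\beta).$$

We also have $|\partial\ell_i|_g^2\le C|\sigma_i|^{-2}$ and $\ell_i\ge1$. After decreasing $\kappa$, Hadamard's inequality gives
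$$h_0^n\le g^n\prod_i\Big(1+\kappa\frac{|\partial\ell_i|_g^2}{\ell_i^2}\Big)\le e^\varphi\Omega_\delta\le e^{\varphi_\beta}\Omega_\delta .$$

Set
$$h=(1+C_0\beta)h_0,\qquad \Omega=(1+C_0\beta)^ne^{\varphi_\beta}\Omega_\delta.$$
Then $h$ is tame and $\alpha$ is bounded with respect to $\eta$. Moreover $h^n\le\Omega$, $\operatorname{tr}_h\alpha\le n$, and $dd^c\log\Omega=\alpha-t\omega\le\alpha$.

For closed discs centred at $x$,
$$T_f(\alpha)=T_f(\theta)+\langle\varphi_\beta\circ f\rangle-\varphi_\beta(x).$$
Since $\varphi_\beta$ is bounded below, Lemma 4.1 gives (3.1). So Proposition 3.1 applies. The terms $\varphi_\beta(x)$ cancel, leaving
$$\langle\varphi_\beta\circ f\rangle+T_f(\theta)\ge R(f'(0))+\log\frac{(n+1)^nq^n}{(1+C_0\beta)^n\,\Omega_\delta(x)}.$$
Keep $f$ fixed and let $\beta\to0$. ∎

## 5. From supersolutions to a positive current

**Lemma 5.1.** *Let $\theta$ be a smooth closed real $(1,1)$-form on $\mathcal X$. Suppose that $\sup_X\varphi$ is bounded below as $\varphi$ ranges over all supersolutions for $\theta$. Then some sequence of supersolutions converges, in $L^1$ and almost everywhere, to a $\theta$-plurisubharmonic function $\varphi_\infty$ with*
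$$(\theta+dd^c\varphi_\infty)_{ac}^n\ge e^{\varphi_\infty}\omega^n .$$

*Proof.* We use Gaveau's description [Ga] of the determinant as an infimum of traces. Choose $g_1=\omega,g_2,\dots$ dense, in the $C^\infty$ topology, among the Hermitian metrics on $\mathcal X$ with volume form $\omega^n$. Put
$$F_k(\chi)=-\frac1k\log\Big(\frac1k\sum_{j\le k}e^{-k\operatorname{tr}_{g_j}\chi}\Big).$$
This function is smooth and concave in $\chi$. It satisfies $F_k(0)=0$ and
$$\min_{j\le k}\operatorname{tr}_{g_j}\chi\le F_k(\chi)\le\min_{j\le k}\operatorname{tr}_{g_j}\chi+\frac{\log k}k .\tag{5.1}$$
Its derivative at $\chi$ is $\operatorname{tr}_g$, where $g^{-1}$ is a convex combination of $g_1^{-1},\dots,g_k^{-1}$. Concavity of $\log\det$ and of $F_k$ gives
$$g^n\le\omega^n,\qquad \operatorname{tr}_g\chi\le F_k(\chi).\tag{5.2}$$

*Existence.* For each $k$, there is a smooth solution of
$$F_k(\theta+dd^c\varphi_k)=ne^{\varphi_k/n}+\frac{\varphi_k}k .\tag{5.3}$$
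To see this, replace $\theta$ by $s\theta$ and use the continuity method for $s\in[0,1]$. At $s=0$ there is a constant solution. The linearization $\operatorname{tr}_gdd^c-(e^{\varphi/n}+1/k)$ is invertible, which gives openness.

For closedness, the maximum principle gives a $C^0$ bound, since the right side of (5.3) increases from $-\infty$ to $+\infty$. For fixed $k$, the operator is uniformly elliptic and concave in the real Hessian $M$. It is Lipschitz in the base point, with constant $O(1+|M|)$. The Krylov–Safonov estimate, followed by the Evans–Krylov–Caffarelli estimate [CC, Theorems 6.6 and 8.1], bounds the second derivatives in a Hölder norm. Schauder theory gives the higher estimates. These estimates are local, so they apply in orbifold charts.

*Supersolutions.* Take $g$ from (5.2) at $\chi=\theta+dd^c\varphi_k$. Since $\varphi_k\le ne^{\varphi_k/n}$,
$$\operatorname{tr}_g(\theta+dd^c\varphi_k)\le n(1+1/k)e^{\varphi_k/n}.$$
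Thus $\varphi_k+n\log(1+1/k)$ is a supersolution, with metric $(1+1/k)e^{\varphi_k/n}g$.

*Compactness.* At a maximum of $\varphi_k$, the left side of (5.3) is at most $\sup\operatorname{tr}_\omega\theta+1$. So the $\varphi_k$ are uniformly bounded above. By (5.1),
$$\operatorname{tr}_{g_j}(\theta+dd^c\varphi_k)\ge ne^{\varphi_k/n}+\frac{\varphi_k-\log k}{k}\qquad(j\le k).\tag{5.4}$$
Taking $j=1$, we find a constant $C$ such that the functions $w_k=C-\varphi_k$ satisfy
$$w_k\ge0,\qquad w_k-\operatorname{tr}_\omega dd^cw_k\ge0 .$$

By hypothesis, $\inf w_k$ is bounded above. The weak Harnack inequality therefore bounds $w_k$ in $L^1$. Integrating over $X$ shows that the positive measures $(w_k-\operatorname{tr}_\omega dd^cw_k)\omega^n$ have bounded mass. By elliptic compactness, a subsequence of $\varphi_k$ converges in $L^1$ and almost everywhere to a function $\varphi_\infty$.

*The limit.* Put $T=\theta+dd^c\varphi_\infty$. Passing to the limit in (5.4) gives
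$$\operatorname{tr}_{g_j}T\ge ne^{\varphi_\infty/n}$$
as distributions, for every $j$. By density and conformal rescaling, $\operatorname{tr}_gT\ge0$ for every smooth Hermitian metric $g$. Hence $T\ge0$.

Take absolutely continuous parts. At almost every point, the resulting inequality holds for all $j$ at once. At points of $X^\circ$,
$$\inf_j\operatorname{tr}_{g_j}T_{ac}=n\,(T_{ac}^n/\omega^n)^{1/n}.$$
This proves the lemma. ∎

## 6. Proofs of the theorems

### Proof of Theorem A

Choose $q>0$ with $\sup_{I_x}q<1$. Take coordinates centred at $x$ in which $q$ is the standard Hermitian form. Choose $0<r<1$ so that the coordinate ball of radius $2r$ lies in $X^\circ$, and let $S=\{r/2<|v|<r\}$.

Take $\delta=1$ and put
$$t_0=\inf\{t\ge0:L_t\text{ is big}\}.$$
Let $t_0<t\le t_0+1$. Then $L_t$ is big, so Section 4 gives a function $R_t$ satisfying (4.1), with some coefficient $p_t=\mu d$. All constants below are independent of $t$.

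Up to a fixed normalization, $p_t$ is the Lelong number at $x$ of a closed positive current in $L_t$. The masses of these currents are bounded, so $p_t\le C$. By (F3) and (4.1), the mean of $R_t$ over $S$ is at least $-C$.

Let $\varphi$ be any supersolution for $\theta_{1,t}$. Apply (4.3) to the linear discs $f_v(z)=zv$, with $v\in S$. The numbers $T_{f_v}(\theta_{1,t})$ are uniformly bounded. Averaging over $S$, which is invariant under rotations, gives
$$\frac1{|S|}\int_S\varphi\,dV\ge-C_1,\tag{6.1}$$
where $dV$ is Lebesgue measure. The constant $C_1$ depends on neither $t$ nor $\varphi$.

In particular, Lemma 5.1 applies, and its limit $\varphi_\infty$ also satisfies (6.1). By (F1) and Jensen's inequality,
$$\operatorname{vol}(L_t)\ge\int_Xe^{\varphi_\infty}\omega^n\ge c\int_Se^{\varphi_\infty}dV\ge c\,|S|\,e^{-C_1}>0 .$$

By continuity of the volume, $L_{t_0}$ is big. The big cone is open, so $t_0=0$. Thus $K_X+\Delta$ is big. The Kähler manifold $X$ is therefore Moishezon, and hence projective. ∎

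### Proof of Theorem B

We first check that $\nu$ is measurable. Small linear discs show that the forms $q$ in its definition are locally uniformly bounded. Suppose that $x_k\to x$ and $q_k\to q$, with $q_k\le1$ on $I_{x_k}$. Lemma 3.2(3) gives $q(f'(0))\le1$ for every closed disc centred at $x$. By dilation, $q\le1$ on $I_x$. So $\nu$ is upper semicontinuous.

We may assume that $\nu>0$ on a set of positive measure. Then $L_0$ is big by Theorem A. Fix $\delta$ and apply Section 4 with $t=0$.

Outside the polar set of $\psi$, which has measure zero, we have $R\equiv0$. Apply (4.3) to the constant disc and take the supremum over $q$. This gives
$$\nu\le e^\varphi\Omega_\delta\quad\text{almost everywhere}$$
for every supersolution $\varphi$. So Lemma 5.1 applies, and its limit satisfies the same inequality. Hence
$$\int_{X^\circ}\frac{\nu}{\prod_i(1+\delta|\sigma_i|^{-2})}\le\int_Xe^{\varphi_\infty}\omega^n\le\operatorname{vol}(L_0)=(2\pi)^n\operatorname{vol}(K_X+\Delta).$$
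Let $\delta\downarrow0$ and use monotone convergence. ∎

## 7. Proofs of the corollaries

### Proof of Corollary C

In case (1), choose a smooth point $x$ of $Z$ outside $\Xi$, and a small coordinate ball $B\subset Z$ around it. In case (2), take $Z=V$, let $x$ be a smooth point where the map is an immersion, and choose $B$ so that the map is injective on $\overline B$.

The Kobayashi pseudodistance $d_Z$ is continuous, and holomorphic maps do not increase it. In both cases it follows that $d_Z(x,\partial B)>0$. So there is $r>0$ such that every holomorphic map $f:\mathbb D\to Z$ with $f(0)=x$ sends $\{|z|<r\}$ into $B$. Cauchy's estimate then bounds $f'(0)$.

Choose a resolution of $Z$ that is an isomorphism near $x$. Write it as $X\setminus D$, with $X$ smooth projective and $D$ a simple normal crossing divisor. Discs in $X\setminus D$ project to discs in $Z$, so $I_x$ is bounded. By Theorem A, $K_X+D$ is big. ∎

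### Proof of Corollary D

Let $W$ be $X$ or a positive-dimensional connected component of an intersection of components of $D$. Let $D_W$ be the divisor cut on $W$ by the remaining components. No open stratum of $(W,D_W)$ contains a nonconstant entire curve. By Green's theorem [Gr], $W\setminus D_W$ is therefore Kobayashi hyperbolic.

Theorem A shows that $X$ is projective, and that $(K_X+D)|_W=K_W+D_W$ is big for every such $W$.

We now use the following results of Svaldi [Sv]; see also [LZ]. Let $(X,D)$ be a projective simple normal crossing pair whose open strata receive no nonconstant morphism from $\mathbb A^1$. Then $K_X+D$ is nef. It is ample if, in addition, $(K_X+D)^{\dim W}\cdot W>0$ for $W=X$ and for every closed stratum $W$.

Our hypothesis gives nefness. Nefness and bigness on each $W$ give the required positive intersection numbers. ∎
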